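# Polynomially popular differences for squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every set $A\subset[N]^2$ of density $\alpha$ contains at least $(\alpha^8-o(1))N^2$ axis-parallel squares with a common nonzero difference. The same holds in every finite abelian group with exponent $16$. No polynomial bound was previously known. We also obtain a Khintchine-type recurrence theorem for $T^n,S^n,(TS)^n$. The proof adapts Chu's method for corners, using a structure theorem for the counting form and a new inequality for conditional expectations.

## 1. Introduction

Let $P\subset\mathbb Z^m$ be finite. Its *popular difference density* $\mathrm{pdd}_P(\alpha)$ is the largest number such that every $A\subset[N]^m$ with $|A|\ge\alpha N^m$ contains at least $(\mathrm{pdd}_P(\alpha)-o(1))N^m$ translates of $dP$ for some integer $d\ne0$. A basic problem is to decide when this is at least a fixed power of $\alpha$.

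### Previous results

- Green [G1] proved $\mathrm{pdd}_P(\alpha)=\alpha^3$ for three points in $\mathbb Z$. Green and Tao [GT] obtained $\alpha^4$ for $\{0,j,k,j+k\}$.
- For corners, Chu [C] proved an ergodic lower bound with exponent $4$. Work of Mandache [M], Fox, Sah, Sawhney, Stoner and Zhao [FSSSZ], and Berger [B] gives $\mathrm{pdd}_P(\alpha)=\alpha^{4-o(1)}$.
- No polynomial bound holds if $P$ has at least five points, has affine dimension at least three, or consists of four points in nonconvex position in $\mathbb Z^2$ [FSSSZ, SSZ].
- For the square $P=\{0,1\}^2$, Sah, Sawhney and Zhao [SSZ] proved $\mathrm{pdd}_P(\alpha)\le\alpha^{5-o(1)}$. As they note, the best lower bound came from hypergraph removal, and it is far smaller than any power of $\alpha$.
- Berger, Sah, Sawhney and Tidor [BSST] obtained $\alpha^4$ for certain parallelogram patterns over $\mathbb F_p^n$, under rank and spectral hypotheses that exclude squares.

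Whether any exponent works for squares is recorded as open in Green's problem list [G2], in the comments on popular corners. Averaging over all $d$ cannot settle it, since Behrend's construction makes that average smaller than any power of $\alpha$.

### New results

For a finite abelian group $G$ and $f:G^2\to[0,1]$, put
$$S_f(d)=\mathbb E_{x,y}\,f(x,y)f(x+d,y)f(x,y+d)f(x+d,y+d).$$

**Theorem 1.** For all $\varepsilon>0$ and $k\ge1$ there is $\delta>0$ with the following property. Let $G$ be a finite abelian group, let $f:G^2\to[0,1]$ have mean $\alpha$, and let $\kappa_1,\dots,\kappa_k$ be characters of $G$. Then at least $\delta|G|$ elements $d$ satisfy
$$\max_j|\kappa_j(d)-1|<\varepsilon\qquad\text{and}\qquad S_f(d)>\alpha^{16}-\varepsilon.$$
If $2x=0$ has at most $k$ solutions in $G$, then $16$ can be replaced by $8$.

**Corollary 2.** Let $M_1,M_2$ be $m\times k$ integer matrices whose columns together span $\mathbb Q^m$. If $A\subset[N]^m$ has density $\alpha$, then for some nonzero $d\in\mathbb Z^k$,
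$$\#\{x:\ x,\ x+M_1d,\ x+M_2d,\ x+(M_1+M_2)d\in A\}\ge(\alpha^8-o(1))N^m.$$
In particular, for the square and every other nondegenerate parallelogram $P\subset\mathbb Z^2$,
$$\mathrm{pdd}_P(\alpha)\ge\alpha^8.$$

**Corollary 3.** Let $T,S$ generate an ergodic measure-preserving $\mathbb Z^2$-action on a probability space $(X,\mu)$. For every measurable $A$ and every $\varepsilon>0$, the set
$$\{n:\mu(A\cap T^{-n}A\cap S^{-n}A\cap(TS)^{-n}A)>\mu(A)^8-\varepsilon\}$$
is syndetic.

The optimal exponent for squares in $\mathbb Z^2$ therefore lies between $5$ and $8$. We do not determine it, and our proof gives no explicit $\delta$.

### Method

Chu's argument [C] has three parts.

1. Enlarge the system, using Host's magic extensions [H], until the count is described by joins of invariant $\sigma$-algebras.
2. Localize the difference by a weight on a group rotation, following Frantzikinakis [F].
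3. Bound the value at the origin of that group by an inequality for conditional expectations.

We follow this plan. Magic extensions, however, destroy the relation between $T$, $S$ and $TS$, and for three unrelated commuting transformations no polynomial bound holds [DS]. Keeping the relation forces an extra compact abelian group into the description (Section 3). For $\mathbb Z^2$-systems, Austin [A2] describes the corresponding structure using nilsystems; we do not use his theorem.

In Section 5 we enlarge the probability space so that the constraint on this group splits into four terms, one for each corner of the square. The central symmetry of the square then makes repeated Cauchy–Schwarz possible (Section 4).

The use of compact operators on an ultraproduct is inspired by Szegedy [S]. The commutation argument in Section 3 is in the spirit of Host and Kra [HK].

## 2. Ultraproducts

In Sections 2, 3 and 5, $G$ is an ultraproduct of finite abelian groups $G_n$ along a nonprincipal ultrafilter. Each $G^k$ carries its Loeb probability measure. All $\sigma$-algebras are taken modulo null sets, and $T_hF=F(\cdot+h)$.

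We use the following standard facts; see [ES]. Every bounded measurable function agrees a.e. with an ultralimit of uniformly bounded functions on $G_n^k$, and its integral is the ultralimit of their averages. Translations and $GL_k(\mathbb Z)$ preserve the measure. The Loeb measure on $G^{k+l}$ extends the product measure and satisfies Fubini's theorem. These facts have three consequences.

**(U1)** A function that is a.e. invariant under every translation is a.e. constant. Hence countably many translates of any set of positive measure cover $G^k$ a.e.

**(U2)** If $F(x,w)$ is integrable and $F(\cdot,w)$ is $\mathcal F$-measurable for a.e. $w$, then so is $\int F(\cdot,w)\,dw$. To see this, test against $e-\mathbb E(e\mid\mathcal F)$ for bounded $e$.

**(U3)** A *character* of $G$ means an ultralimit of characters. Distinct characters are orthogonal. If a bounded $e$ is orthogonal to all characters, then the largest Fourier coefficient of its finite representatives has ultralimit zero. In particular,
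$$\int e(y-x)e_1(x)e_2(y)=0\qquad\text{for all bounded }e_1,e_2.$$

## 3. The tetrahedral form

Given vertices $x_0,x_1,\ldots\in G$ and a function $A$ on $G^2$, write $A[ijk]=A(x_j-x_i,x_k-x_j)$. Put $(r,s,t)=(x_1-x_0,x_2-x_1,x_3-x_2)$ and
$$\begin{aligned}\Lambda(A,B,C,D)&=\int A[012]\,B[023]\,\overline{C[013]\,D[123]}\\&=\int A(r,s)B(r+s,t)\overline{C(r,s+t)D(s,t)}.\end{aligned}$$
Cauchy–Schwarz in $t$, and then in $(r,s)$, gives
$$|\Lambda(A,B,C,D)|\le\|A\|_2\|B\|_2\|C\|_2\|D\|_\infty.\tag{3.1}$$

Let $\mathcal E_2$ be the $\sigma$-algebra on $G^2$ generated by the measurable functions of $r$, of $s$ and of $r+s$. Let $\mathcal E_3$ be the $\sigma$-algebra on $G^3$ generated in the same way by the six differences $x_j-x_i$. Both are translation invariant.

An *eigenfunction* is a measurable $\chi:G^2\to S^1$ such that $\bar\chi\,T_h\chi$ is $\mathcal E_2$-measurable for every $h\in G^2$. It is *trivial* if it is $\mathcal E_2$-measurable. Its *class* is its coset modulo the trivial eigenfunctions. It is a *cocycle* if
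$$\partial\chi=\chi[123]\,\bar\chi[023]\,\chi[013]\,\bar\chi[012]$$
is $\mathcal E_3$-measurable. The cocycles form a group containing the trivial eigenfunctions. Bilinear phases are examples.

**Lemma 4.** Let $\mathcal F$ be a translation-invariant $\sigma$-algebra on $G^k$. Suppose that $|\chi|=1$ and that every $\bar\chi\,T_h\chi$ is $\mathcal F$-measurable. Then either $\chi$ is $\mathcal F$-measurable or $\mathbb E(\chi\mid\mathcal F)=0$.

*Proof.* We have $T_h\mathbb E(\chi\mid\mathcal F)=(\bar\chi\,T_h\chi)\,\mathbb E(\chi\mid\mathcal F)$. So $\bar\chi\,\mathbb E(\chi\mid\mathcal F)$ is translation invariant, hence constant. ∎

Thus the spaces $V_\chi=\chi L^2(\mathcal E_2)$ are orthogonal for distinct classes. The orthogonal projection onto $V_\chi$ is $P_\chi A=\chi\,\mathbb E(\bar\chi A\mid\mathcal E_2)$, which preserves boundedness.

**Proposition 5.** For bounded $A,B,C,D$,
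$$\Lambda(A,B,C,D)=\sum_\chi\Lambda(P_\chi A,P_\chi B,P_\chi C,P_\chi D),$$
where the sum is over classes of cocycles.

*Proof.* Let $\mathcal V$ be the closed span of the $V_\chi$, over all eigenfunctions $\chi$. Let $\mathcal N$ be the closed space of all $A\in L^2(G^2)$ with $\Lambda(A,B,C,D)=0$ for all bounded $B,C,D$. The main task is to show $\mathcal V^\perp\subset\mathcal N$.

Let $\mathfrak M$ be the $*$-algebra spanned by the operators $mT_h$, where $m\in L^\infty(\mathcal E_2)$ and $h\in G^2$. Its commutant $\mathfrak M'$ contains each $P_\chi$ and the projection onto $\mathcal V^\perp$.

**Step 1: moving operators between arguments.** For $S\in\mathfrak M'$, $A,B,C\in L^2$ and bounded $D$,
$$\Lambda(SA,B,C,D)=\Lambda(A,B,S^*C,D)=\Lambda(A,SB,C,D).\tag{3.2}$$
Indeed, if $B$ is bounded and $t$ is fixed, the remaining integral has the form $\langle M_tA,C\rangle$ with $M_t\in\mathfrak M$. If $A$ is bounded and $s$ is fixed, it has the form $\langle M_sB,C\rangle$. These give the two equalities, and (3.1) removes the boundedness assumptions.

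Fixing $r$ similarly gives, for bounded functions,
$$\Lambda(A,P_\chi B,C,D)=\Lambda(A,B,C,P_\chi D).\tag{3.3}$$
For $S_1,S_2\in\mathfrak M'$, repeated use of (3.2) yields
$$\Lambda(S_1S_2A,B,C,D)=\Lambda(A,S_2S_1B,C,D)=\Lambda(S_2S_1A,B,C,D).\tag{3.4}$$

**Step 2: an algebra of compact operators.** Call a kernel $k\in L^2(G^4)$ *admissible* if $w\mapsto k(w,w+h)$ is $\mathcal E_2$-measurable for a.e. $h\in G^2$. Admissible kernels form a closed subspace that is stable under adjoints. By (U2), the composition of two admissible kernels is admissible, and it is measurable for the product $\sigma$-algebra on $G^2\times G^2$.

Let $\mathfrak A$ consist of the integral operators with admissible, product-measurable kernels. For such kernels the $L^2$ norm equals the Hilbert–Schmidt norm. So $\mathfrak A$ is a $*$-algebra of compact operators that is closed in Hilbert–Schmidt norm. Also $\mathfrak M\mathfrak A\subset\mathfrak A$.

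Let $K\in\mathfrak A$ be self-adjoint and let $\lambda\neq0$ be an eigenvalue. The spectral projection for $\lambda$ lies in $\mathfrak A$: it is the Hilbert–Schmidt limit of $Kp_j(K)$, for polynomials $p_j$ tending uniformly to $\lambda^{-1}1_{\{\lambda\}}$ on the spectrum. Every orthogonal projection in $\mathfrak A$ has finite rank, so it is a sum of minimal ones. For a minimal projection $Q$, the spectral theorem gives $Q\mathfrak AQ=\mathbb CQ$.

**Step 3: a function killed by all minimal projections lies in $\mathcal N$.** Suppose that $\Lambda(A,B,C,D)\ne0$ with $B,C,D$ bounded. Cauchy–Schwarz in $(r,s+t)$ removes $C$ and gives
$$\int A(r,s)\,\overline{B(r+s',s+t-s')}\;\Big[B(r+s,t)\,\overline{D(s,t)A(r,s')}\,D(s',s+t-s')\Big]>0.$$
Put $w=(r,s)$ and $h=(s',t-s')$. The second factor is $\overline{B(w+h)}$. For fixed $h$, the bracket is a product of functions of $r$, $s$ and $r+s$.

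The integral is therefore $\langle A,KB\rangle$, where $K$ has an admissible kernel. Hence $KK^*A\ne0$. Since $KK^*\in\mathfrak A$, some minimal projection does not kill $A$.

**Step 4: the range of a minimal projection $Q$ lies in $\mathcal N$ or in $\mathcal V$.**

First suppose that $Q$ has rank at least two. Let $e$ be any unit vector in its range, and choose another such vector $e'\perp e$. For $M\in\mathfrak M$, the operator $QMQ$ is a scalar multiple of $Q$. Hence
$$\langle Me,e\rangle=\langle Me',e'\rangle,\qquad\langle Me,e'\rangle=0.$$
So $Me\mapsto Me'$ extends to a partial isometry $S\in\mathfrak M'$ that vanishes on $(\mathfrak Me)^\perp$. It satisfies $S^*Se=e$ and $SS^*e=0$. By (3.4), $e\in\mathcal N$.

Now suppose that the range is spanned by a unit vector $e$. The kernel of $Q$ is $e\otimes\bar e$, so $e\,\overline{T_he}$ is $\mathcal E_2$-measurable for a.e. $h$. For an arbitrary $h$, the function
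$$(e\,\overline{T_{h'}e})(T_{h'}e\,\overline{T_he})=e\,\overline{T_he}\,|T_{h'}e|^2$$
is then $\mathcal E_2$-measurable for a.e. $h'$. Integrating in $h'$ shows that $e\,\overline{T_he}$ is $\mathcal E_2$-measurable for every $h$.

By (U1), there are translates $e_1,e_2,\dots$ of $e$ whose supports cover $G^2$ a.e. At each point put $\chi=e_j/|e_j|$, where $j$ is least with $e_j\ne0$. The supports and all products $\bar e_i\,T_he_j$ are $\mathcal E_2$-measurable. So $\chi$ is an eigenfunction and $e\in V_\chi$.

**Step 5: conclusion.** By Steps 3 and 4, $\mathcal N+\mathcal V$ is dense in $L^2(G^2)$. By (3.2), the projection onto $\mathcal V^\perp$ maps $\mathcal N$ into itself. Thus $\mathcal V^\perp\subset\mathcal N$, and
$$\Lambda(A,B,C,D)=\sum_\chi\Lambda(P_\chi A,B,C,D),$$
summed over classes of eigenfunctions.

Since $P_\chi^2=P_\chi$, equations (3.2) and (3.3) let us insert $P_\chi$ in all four arguments. The resulting integrand is $\overline{\partial\chi}$ times an $\mathcal E_3$-measurable function. By Lemma 4 for $\mathcal E_3$, its integral vanishes unless $\chi$ is a cocycle. ∎

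## 4. An inequality for conditional expectations

Let $U$ be a compact metrizable abelian group, and let $\iota$ be a continuous automorphism with $\iota^2=1$. On one probability space, consider random variables $a,b,u,v$ with values in standard Borel spaces, together with $p,q\in U$ and $F\in[0,1]$. We call this the *original* space.

Let $\mathbf m$ be the law of six independent variables $\boldsymbol\xi=(a,a',b,b',u,v)$ with the same marginals, where $a'$ and $b'$ are distributed as $a$ and $b$. Write $\boldsymbol\xi^{\rm sw}=(a',a,b',b,u,v)$. Let
$$B(\boldsymbol\xi)=B_1(a,b,v)+B_2(a,b',u)+B_3(a',b,u)+B_4(a',b',v),\tag{4.1}$$
where the $B_i$ are Borel and $U$-valued. Assume the following.

- **(H1)** In the original space, each of $(a,b,v,p)$ and $(a,b,u,q)$ has independent entries, and $p$ and $q$ are Haar distributed.
- **(H2)** In the original space, $(1-\iota)(q-p)=B(a,a,b,b,u,v)$ a.s.
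- **(H3)** $B(\boldsymbol\xi^{\rm sw})=-\iota B(\boldsymbol\xi)$ for $\mathbf m$-a.e. $\boldsymbol\xi$.

Put $g(a,b,v,p)=\mathbb E(F\mid a,b,v,p)$ and $h(a,b,u,q)=\mathbb E(F\mid a,b,u,q)$. Define
$$R=q-p-\iota(q'-p'),$$
$$\Theta=g(a,b,v,p)\,h(a,b',u,q)\,h(a',b,u,q')\,g(a',b',v,p').\tag{4.2}$$
Let $\lambda$ be the law obtained by drawing $\boldsymbol\xi$ from $\mathbf m$, and then drawing $(p,q,q',p')$ from Haar measure on the coset $\{R=B(\boldsymbol\xi)\}\subset U^4$.

**Proposition 6.** We have $\mathbb E_\lambda\Theta\ge(\mathbb EF)^{16}$. If $u$ and $v$ are independent in the original space, then $\mathbb E_\lambda\Theta\ge(\mathbb EF)^8$.

*Proof.* Write $\alpha=\mathbb EF$. We use two elementary facts. First, for $\Phi,\Psi$ with values in $[0,1]$,
$$\mathbb E\big[\mathbb E(\Phi\mid\mathcal F)\,\mathbb E(\Psi\mid\mathcal F)\big]\ge\mathbb E\big[\mathbb E(\Phi\Psi\mid\mathcal F)^2\big]\ge(\mathbb E\,\Phi\Psi)^2.\tag{4.3}$$

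The second is *separation*. Suppose that $X,Y,Y'$ are independent and that $C_1(X,Y)+C_2(X,Y')$ is a.s. a function of $(Y,Y')$. Then a.s.
$$C_1=c_1(Y)+k(X),\qquad C_2=c_2(Y')-k(X)$$
for some functions $c_1,c_2,k$. Indeed, take $c_i=C_i(x_0,\cdot)$ for a typical $x_0$. Given $X$, the variables $C_1-c_1$ and $c_2-C_2$ are equal and independent, hence constant.

**Step 0: normalization.** Add $B_1(a,b,v)$ to $p$ and $B_1(a',b',v)$ to $p'$. Subtract $B_2(a,b',u)$ from $q$ and $B_2(a',b,u)$ from $q'$. Make the same changes in the original space, with $a'=a$ and $b'=b$, and shift $g,h$ accordingly. This preserves (H1)–(H3) and $\mathbb E_\lambda\Theta$. It replaces $B$ by
$$C_1(a',b,u)+C_2(a',b',v),\qquad C_1=B_3+\iota B_2,\quad C_2=B_4+\iota B_1.$$

The new $B$ does not depend on $a$. By (H3), it a.e. does not depend on $a'$ either. Separation gives $C_1=c_1(b,u)+k(a')$ and $C_2=c_2(b',v)-k(a')$. By (H1), these two identities also hold in the original space. We may therefore assume
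$$B(\boldsymbol\xi)=c_1(b,u)+c_2(b',v).$$

In the rest of this proof, a bar denotes reduction modulo the closed subgroup $(1-\iota)U$. By (H3),
$$\bar c_1(b,u)+\bar c_2(b,v)=-\bar c_1(b',u)-\bar c_2(b',v)\qquad\mathbf m\text{-a.e.}$$
So the left side does not depend on $b$. Separation gives
$$\bar c_1(b,u)=\ell_1(u)+k'(b),\qquad\bar c_2(b,v)=-\ell_2(v)-k'(b).$$

By (H1) and (H2), $\ell_1(u)=\ell_2(v)$ a.s. in the original space. Call this common value $\ell$. Let $\eta$ be the coupling of $u$ and $v$ in which they share the value $\ell$ and are conditionally independent given it. If $u,v$ were originally independent, then $\ell$ is constant and $\eta$ is the product coupling.

**Step 1: two factors.** Define a law $\mu_1$ as follows. Draw $a$, $b$, $(u,v)\sim\eta$ and a Haar element $p$ independently. Given these, draw $n$ from Haar measure on
$$\{n:(1-\iota)n=c_1(b,u)+c_2(b,v)\}.$$
This coset is nonempty because $\ell_1(u)=\ell_2(v)$. Put $q=p+n$.

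Under $\mu_1$, each of $(a,b,v,p)$ and $(a,b,u,q)$ has its original law. Both there and in the original space,
$$\tau:=(1-\iota)p+c_2(b,v)=(1-\iota)q-c_1(b,u).$$

Under $\mu_1$, given $(a,b,u,v)$, the variable $\tau$ is Haar on the coset $\bar\tau=-\ell-k'(b)$. This coset depends on $(u,v)$ only through $\ell$, and $(b,\tau)$ determines $\ell$. Given also $\tau$, the variables $p,q$ are independent and Haar on their respective fibres of $1-\iota$. It follows that $(v,p)$ and $(u,q)$ are conditionally independent given $(a,b,\tau)$. Therefore
$$\mathbb E_{\mu_1}[gh]=\mathbb E\big[\mathbb E(g\mid a,b,\tau)\,\mathbb E(h\mid a,b,\tau)\big]=\mathbb E\big[\mathbb E(F\mid a,b,\tau)^2\big]\ge\alpha^2,$$
where the last two expectations are in the original space.

**Step 2: duplicating $a$.** Under $\mu_1$, the pair $(a,p)$ is independent of $(b,u,v,n)$. Add an independent copy $(a',p')$, and put $b'=b$ and $q'=p'+n$. The resulting law $\mu_2$ satisfies $R=B(\boldsymbol\xi)$, and
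$$\mathbb E_{\mu_2}\Theta=\mathbb E_{\mu_1}\big[\mathbb E_{\mu_1}(gh\mid b,u,v,n)^2\big]\ge\alpha^4.$$

**Step 3: separating $b$ and $b'$.** The equation $R=B$ can be written as
$$m:=p+\iota q'+c_1(b,u)=q+\iota p'-c_2(b',v).$$
Under $\mu_2$, given $\boldsymbol\xi$, each of $(p,q')$ and $(q,p')$ is Haar on $U^2$. So $m$ is Haar and independent of $\boldsymbol\xi$.

Resample $(b,p,q')$ and $(b',q,p')$ independently from their conditional laws given $(a,a',u,v,m)$. In the new law $\mu_3$, the variables $a,a',b,b',(u,v),p,q,m$ are independent, and $p,q,m$ are Haar. Thus $(p,q,q',p')$ is Haar on $\{R=B(\boldsymbol\xi)\}$.

Apply (4.3), with $\Phi$ the product of the first and third factors of $\Theta$, and $\Psi$ the product of the other two. This gives $\mathbb E_{\mu_3}\Theta\ge\alpha^8$. If $\eta$ is the product coupling, then $\mu_3=\lambda$ and we are done.

**Step 4: separating $u$ and $v$.** In general, write $R=B$ as
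$$m':=p-\iota p'+c_2(b',v)=q-\iota q'-c_1(b,u).$$
Under $\mu_3$, given $\boldsymbol\xi$, each of $(p,p')$ and $(q,q')$ is Haar on $U^2$. Resample $(v,p,p')$ and $(u,q,q')$ independently given $(a,a',b,b',m')$. As in Step 3, the resulting law is $\lambda$. Applying (4.3) to the product of the two $g$ factors and the product of the two $h$ factors gives $\mathbb E_\lambda\Theta\ge\alpha^{16}$. ∎

## 5. Proof of Theorem 1

Suppose that the theorem fails for some $\varepsilon$ and $k$. Let $c\in\{8,16\}$ be the relevant exponent. Take counterexamples in which the proportion of suitable $d$ tends to zero, and pass to the ultraproduct. We obtain $f:G^2\to[0,1]$ of mean $\alpha$ and characters $\kappa_j$ such that, for a.e. $d$,
$$\max_j|\kappa_j(d)-1|\ge\varepsilon\quad\text{or}\quad S_f(d)\le\alpha^c-\varepsilon.\tag{5.1}$$

### 5.1. Squares as tetrahedra

Write $A^{\mathsf T}(r,s)=A(s,r)$ and $f_1(r,s)=f(r,r+s)$. Take the vertices
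$$x_0,\qquad x_1=x_0+x,\qquad x_2=x_0+y,\qquad x_3=x_0+x+y+d.\tag{5.2}$$
Then
$$f(x,y)f(x+d,y)f(x,y+d)f(x+d,y+d)=f_1[012]\,f^{\mathsf T}[023]\,f[013]\,f_1^{\mathsf T}[123].\tag{5.3}$$

Transposition preserves $\mathcal E_2$ and eigenfunctions. It also preserves cocycles, since $\partial(\chi^{\mathsf T})(r,s,t)=\overline{\partial\chi(t,s,r)}$. Choose a countable, transposition-invariant group $\Sigma$ of cocycle classes containing all those with $P_\chi f\ne0$ or $P_\chi f_1\ne0$.

The group of trivial eigenfunctions is divisible, so representatives for $\Sigma$ can be chosen multiplicatively. This gives a measurable map $\phi:G^2\to U:=\widehat\Sigma$ such that $\gamma\circ\phi$ represents $\gamma$ for each $\gamma\in\Sigma$. We write $U$ additively. By Lemma 4, $\phi$ is Haar distributed and independent of $\mathcal E_2$.

Let $\iota$ be the involution of $U$ dual to transposition. Then
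$$\theta:=\iota\phi^{\mathsf T}-\phi$$
is $\mathcal E_2$-measurable. Also
$$\beta:=\sum_\sigma\epsilon_\sigma\phi[\sigma]$$
is $\mathcal E_3$-measurable. Here $\sigma$ runs over the four faces of $0123$, and $\epsilon_\sigma=(-1)^i$ if $\sigma$ omits $i$.

Let $\mathcal K$ be generated by $\mathcal E_2$ and $\phi$. It is transposition invariant, and $L^2(\mathcal K)=\bigoplus_{\chi\in\Sigma}V_\chi$.

### 5.2. Edge labels and the rotation

The functions $\theta$, $\beta$, $\mathbb E(f\mid\mathcal K)$ and $\mathbb E(f_1\mid\mathcal K)$ depend only on $\phi$ and countably many functions of single edges. Collect the latter into a measurable map $\xi:G\to Y$, with $Y$ standard Borel. Then $\theta$ and $\beta$ are Borel functions of three and six *edge labels* $\xi(x_j-x_i)$, respectively. There are also Borel functions $g,h$ with values in $[0,1]$ such that
$$\begin{aligned}\mathbb E(f_1\mid\mathcal K)(r,s)&=g(\xi(r),\xi(r+s),\xi(s),\phi(r,s)),\\ \mathbb E(f\mid\mathcal K)(r,s)&=h(\xi(r),\xi(s),\xi(r+s),\phi(r,s)).\end{aligned}\tag{5.4}$$

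Adjoin $\kappa_1,\dots,\kappa_k$ to $\xi$. Next adjoin the countably many characters that are not orthogonal to $L^2(\sigma(\xi))$, and repeat this countably often. Now every character is either $\sigma(\xi)$-measurable or orthogonal to $L^2(\sigma(\xi))$.

The measurable characters form a countable group. Let $Z$ be its compact dual, and let $\pi:G\to Z$ be the evaluation homomorphism. It sends Loeb measure to Haar measure. Include $\pi$ as a coordinate of $\xi$, and let $\nu_z$ be the conditional law of $\xi$ given $\pi=z$.

The *standard law* on a finite ordered vertex set is defined as follows. Choose independent Haar elements $z_i\in Z$. Given these, choose independent labels $\xi_{ij}\sim\nu_{z_j-z_i}$ for $i<j$.

**Lemma 7.**

(a) If $(x_0,\dots,x_l)$ is uniform in $G^{l+1}$, then $z_i=\pi(x_i)$ and $\xi_{ij}=\xi(x_j-x_i)$ have the standard law.

(b) If $2x=0$ has at most $k$ solutions in each $G_n$, then $\xi(x+y)$ and $\xi(y-x)$ are conditionally independent given $(\pi(x),\pi(y))$.

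*Proof.* For bounded Borel $\Phi$, the function $\Phi(\xi(x))-\int\Phi\,d\nu_{\pi(x)}$ is orthogonal to every character.

For (a), consider the integral of $\prod_i\psi_i(z_i)\prod_{i<j}\Phi_{ij}(\xi_{ij})$, with all factors bounded. Fix all vertices except $x_i,x_j$. By (U3), we may replace $\Phi_{ij}(\xi_{ij})$ by $\int\Phi_{ij}\,d\nu_{z_j-z_i}$. Do this for each edge in turn.

For (b), let $\psi,\psi'$ be characters of $G_n$. The average $\mathbb E\,\psi(x)\psi'(y)e_1(x+y)e_2(y-x)$ is a sum of at most $k$ products of a Fourier coefficient of $e_1$ and one of $e_2$. So (U3) permits the same replacement for both labels. ∎

Given a randomly labelled complete graph, we *adjoin an ideal vertex* $*$ as follows. Place it last in the order, choose an independent Haar element $z_*$, and choose conditionally independent labels $\xi_{i*}\sim\nu_{z_*-z_i}$. This preserves the standard law. We write $\beta[ijkl]$ and $\theta[ijk]$ for the Borel functions $\beta,\theta$ evaluated at the indicated labels.

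**Lemma 8.** Suppose that the complete graph on $0,1,2,3,o$ is randomly labelled, and that each tetrahedron $\sigma o$ has the standard law. Adjoin an ideal vertex $*$. Then a.s.
$$\sum_\sigma\epsilon_\sigma\beta[\sigma o]=\sum_\sigma\epsilon_\sigma\beta[\sigma*].$$

*Proof.* For five uniform vertices in $G$, the alternating sum of the five values of $\beta$ is zero, because each value of $\phi$ occurs twice with opposite signs. By Lemma 7(a), this identity holds a.s. under the standard law. Applying it to $i,j,k,o,*$ gives
$$\beta[ijk*]-\beta[ijko]=\beta[jko*]-\beta[iko*]+\beta[ijo*].$$
In the signed sum over the four faces $ijk$, all terms on the right cancel. ∎

### 5.3. The law of a square

In (5.2), let $(x_0,x,y)$ be uniform, and let $d$ be either uniform or fixed. Put
$$a=\xi_{01},\quad a'=\xi_{23},\quad b=\xi_{02},\quad b'=\xi_{13},\quad u=\xi_{03},\quad v=\xi_{12}.$$
These are the labels of $x,\ x+d,\ y,\ y+d,\ x+y+d,\ y-x$. Call this tuple $\boldsymbol\xi$. Put also
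$$p=\phi[012],\quad q=\phi[013],\quad q'=\phi^{\mathsf T}[023],\quad p'=\phi^{\mathsf T}[123],$$
and define $R$ and $\Theta$ as in Section 4, using the functions $g,h$ of (5.4). Then $\Theta$ is the product (5.3) with each of the four functions replaced by its conditional expectation on $\mathcal K$.

Adjoin an ideal vertex, and set
$$W=(z_0,z_1,z_2,z_3,z_*,\xi_{0*},\xi_{1*},\xi_{2*},\xi_{3*}),$$
$$B_W(\boldsymbol\xi)=-\sum_\sigma\epsilon_\sigma\beta[\sigma*]-\theta[023]+\theta[123].$$
For fixed $W$, this function has the form (4.1). We claim that
$$R=B_W(\boldsymbol\xi)\quad\text{a.s.},\tag{5.5}$$
both for uniform $d$ and for each fixed $d$, including $d=0$.

To prove this, add a further uniform vertex $x_o\in G$. Even for fixed $d$, any three of the vertices (5.2), together with $x_o$, are uniform in $G^4$. So a.s.
$$\beta[ijko]=\phi[jko]-\phi[iko]+\phi[ijo]-\phi[ijk].$$
Taking the signed sum over faces and using Lemma 8 gives
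$$\sum_\sigma\epsilon_\sigma\phi[\sigma]=-\sum_\sigma\epsilon_\sigma\beta[\sigma o]=-\sum_\sigma\epsilon_\sigma\beta[\sigma*].$$
Since $\iota\phi^{\mathsf T}=\phi+\theta$, this is (5.5).

For $\zeta\in Z$, define a law $\lambda_\zeta$ in three stages.

1. Choose independent Haar elements $z_0,z_1,z_2$, and put $z_3=z_1+z_2-z_0+\zeta$.
2. Choose independent labels $\xi_{ij}\sim\nu_{z_j-z_i}$, and adjoin an ideal vertex.
3. Choose $(p,q,q',p')$ from Haar measure on $\{R=B_W(\boldsymbol\xi)\}$.

For uniform $d$, the triple $(p,q,q')$ is Haar on $U^3$ and independent of $\mathcal E_3$. Indeed, the integral of a character of this triple against a product of six edge functions has the form $\Lambda(A_1,A_2,A_3,1)$, with $A_i\in V_{\chi_i}$. By Proposition 5, it vanishes unless all three classes are trivial.

Together with Lemma 7(a) and (5.5), this shows that **$\lambda_\zeta$ is a version of the conditional law of $(W,\boldsymbol\xi,p,q,q',p')$ given $\pi(d)=\zeta$.**

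Let $X_1,\dots,X_4$ be the four argument tuples in (4.2).

**Lemma 9.** For bounded Borel $\Phi_i$, the map $\zeta\mapsto\mathbb E_{\lambda_\zeta}\prod_{i=1}^4\Phi_i(X_i)$ is continuous.

*Proof.* Split $B_W$ into its four face terms $B_i$. We can realize $(p,q,q',p')$ as
$$(p_0-B_1,\ q_0+B_2,\ q'_0-\iota B_3,\ p'_0+\iota B_4),$$
where $(p_0,q_0,q'_0,p'_0)$ is Haar on $\{R=0\}$ and independent of all labels. Each $\Phi_i(X_i)$ is then a bounded function of one of these Haar coordinates and the six labels on one tetrahedron $\sigma*$. The joint law of these seven variables does not depend on $\zeta$.

Approximate each of the four functions in $L^1$ by finite sums of products of single-variable functions, keeping the same sup bound. Conditional expectations on finite product partitions will do. The resulting error in the expectation is uniform in $\zeta$.

After this approximation, the expectation is a finite linear combination of integrals
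$$\int\prod_{i<j}e_{ij}(z_j-z_i)\,dz_0\,dz_1\,dz_2\,dz_*,$$
with bounded $e_{ij}$ and $i,j\in\{0,1,2,3,*\}$. Each argument is a Haar variable translated by $0$ or $\pm\zeta$. Continuity of translation in $L^1(Z)$ finishes the proof. ∎

In particular, $J(\zeta)=\mathbb E_{\lambda_\zeta}\Theta$ is continuous. For every continuous $\psi$ on $Z$,
$$\int_G\psi(\pi(d))\,S_f(d)\,dd=\int_Z\psi(\zeta)J(\zeta)\,d\zeta.\tag{5.6}$$
It suffices to check this when $\psi$ is a character. Since $d=t-r$, the weight can then be absorbed into two faces of (5.3) as $\mathcal E_2$-measurable multipliers. These commute with every $P_\chi$. By Proposition 5 and the choice of $\Sigma$, we may replace all four functions by their conditional expectations on $\mathcal K$. This gives (5.6).

### 5.4. The value at zero

**Lemma 10.** $J(0)\ge\alpha^c$.

*Proof.* Consider the configuration of Section 5.3 with $d=0$, and put $F=f(x,y)$. The variable $W$ has the same law here as under $\lambda_0$. We apply Proposition 6, taking as original space the conditional law of $(a,b,u,v,p,q,F)$ given a typical $W$.

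*Hypotheses (H1) and (H2).* The variable $W$ determines $(\pi(x),\pi(y))$ and is conditionally independent of $(x,y)$ given that pair. The pair is also determined by $(a,b)$. So (H1) follows from Lemma 7(a) for triangles and the independence of $\phi$ from $\mathcal E_2$. By (5.4), the conditional expectations in Proposition 6 are our functions $g,h$. Equation (5.5) at $d=0$ is (H2).

The conditional laws of $a,b,u,v$ are
$$\nu_{z_1-z_0},\quad\nu_{z_2-z_0},\quad\nu_{z_3-z_0},\quad\nu_{z_2-z_1}.$$
Hence the law $\lambda$ of Proposition 6 is $\lambda_0$ conditioned on $W$. If $c=8$, Lemma 7(b) shows that $u$ and $v$ are independent in the original space.

*Hypothesis (H3).* The measure-preserving map
$$(x,y,d)\mapsto(x+d,y+d,-d)$$
exchanges $(a,b,p,q)$ with $(a',b',p',q')$ and fixes $u,v$. So for a.e. $\zeta$,
$$\mathbb E_{\lambda_\zeta}\prod_i\Phi_i(X_i)=\mathbb E_{\lambda_{-\zeta}}\prod_i\Phi_i(X_{5-i}).$$
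By Lemma 9, this also holds at $\zeta=0$. Thus the law of $(X_1,\dots,X_4)$ under $\lambda_0$ is invariant under the exchange.

Next, adjoin two ideal vertices to the labels on $0123$ under $\lambda_0$. Their labels to $0,1,2,3$ are conditionally independent and identically distributed given $\boldsymbol\xi$, because $\boldsymbol\xi$ determines the differences $z_j-z_i$. By Lemma 8, both vertices give the same value of $B_W(\boldsymbol\xi)$. Therefore
$$R=B_W(\boldsymbol\xi)=B^0(\boldsymbol\xi)\qquad\lambda_0\text{-a.s.},$$
for a function $B^0$ of $\boldsymbol\xi$ alone.

The exchange sends $R$ to $-\iota R$, so $B^0(\boldsymbol\xi^{\rm sw})=-\iota B^0(\boldsymbol\xi)$ a.s. Given $W$, the law of $\boldsymbol\xi$ is the product law $\mathbf m$, which is invariant under the exchange. This proves (H3) for a.e. $W$.

Proposition 6 and Jensen's inequality now give
$$J(0)\ge\mathbb E\big[\mathbb E(F\mid W)^c\big]\ge\alpha^c.\qquad∎$$

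To finish, choose a continuous $\psi\ge0$ on $Z$ with integral one, supported in a neighbourhood of $0$ on which $J>\alpha^c-\varepsilon$ and all $|\kappa_j-1|<\varepsilon$. The right side of (5.6) exceeds $\alpha^c-\varepsilon$. By (5.1), the left side does not. This contradiction proves Theorem 1. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** Let $\Delta$ be a nonzero $m\times m$ minor of $(M_1\ M_2)$. Choose $N'\in[N,N+|\Delta|]$ coprime to $\Delta$, and put $G=(\mathbb Z/N'\mathbb Z)^k$. The equation $2x=0$ has at most $2^k$ solutions in $G$.

The map $(x,y)\mapsto M_1x+M_2y$ is onto $(\mathbb Z/N'\mathbb Z)^m$. So $f(x,y)=1_A(M_1x+M_2y)$ has mean $\alpha-o(1)$, and $S_f(d)$ is the density of the required pattern modulo $N'$.

Apply Theorem 1 with error $\eta$ and the characters $d\mapsto e^{2\pi id_j/N'}$. For large $N$, we obtain a nonzero $d\in\mathbb Z^k$ with $\|d\|_\infty\le\eta N'$ and $S_f(d)>\alpha^8-2\eta$. Only $O_{M_1,M_2}(\eta N^m)$ of these configurations wrap around. Since $\eta$ is arbitrary, the result follows. ∎

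**Proof of Corollary 3.** We use Austin's convergence theorem [A1]. It states that for commuting measure-preserving $\mathbb Z^l$-actions $T_i$ and bounded $f_i$, the averages of $\prod_i f_i\circ T_i^{\,n}$ converge in $L^2$ along every Følner sequence, to a limit independent of the sequence.

Let $F_n$ be the indicator of the intersection in the statement, and put $I_n=\int F_n\,d\mu$. For $w=(i,j)$ write $T^w=T^iS^j$, and set
$$e(N,H)=\mathbb E_{|n|\le N}\big\|\mathbb E_{w\in[H]^2}F_n\circ T^w-I_n\big\|_2^2.$$
Expanding the square gives a difference of two multiple correlation averages, on $X$ and on $X^2$, over the box $[-N,N]\times[H]^4$. By Austin's theorem, the joint limit as $N,H\to\infty$ exists. For fixed $N$, the mean ergodic theorem gives $e(N,H)\to0$ as $H\to\infty$. Hence $e(N,N)\to0$.

For each large $N$ we can therefore choose $\omega\in X$ with two properties:

- the set $A_\omega=\{w\in[N]^2:T^w\omega\in A\}$ has density $\mu(A)+o(1)$;
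- $\mathbb E_{w\in[N]^2}F_n(T^w\omega)=I_n+o(1)$ for all but $o(N)$ values of $|n|\le N$.

Apply Theorem 1 to $A_\omega\subset(\mathbb Z/N\mathbb Z)^2$, with a small error and the character $e^{2\pi id/N}$. Discard wraparound as above. This gives at least $(\delta-o(1))N$ integers $|n|\le N$ with $I_n>\mu(A)^8-\varepsilon/2$, where $\delta>0$ depends only on $\varepsilon$.

Finally, let $\Psi(t)=\max(0,t-\mu(A)^8+\varepsilon)$. Apply Austin's theorem to the Cartesian powers of $X$, and approximate $\Psi$ uniformly by polynomials. It follows that the averages of $\Psi(I_n)$ over all intervals of length tending to infinity have one common limit. By the previous paragraph this limit is positive. So $\Psi(I_n)$ cannot vanish on arbitrarily long intervals. ∎
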